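\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\coker}{coker}

\begin{document}
\title[Finiteness for dual complexes and links]{Finiteness for dual
complexes and links of threefold singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Kapovich and Koll\'ar, every finitely presented group
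is the fundamental group of the link of an isolated threefold
singularity. We show that this freedom is lost once the second Betti
number of the link is bounded: only finitely many torsion-free
hyperbolic groups without cyclic splittings then occur. The proof rests
on an inequality of Bogomolov--Miyaoka--Yau type, which bounds the
branching of the dual complex of a resolution in terms of the link. For
a rational singularity, the bound depends only on the rank of the local
class group.
\end{abstract}

\maketitle

\section{Introduction}
Fix a normal isolated singularity $o\in X$ of a complex algebraic
threefold and denote its link by $M$. We call a resolution
$f\colon Y\to X$ \emph{good} if it is an isomorphism outside $o$, the
fiber $Z=\sum Z_i$ over $o$ is a simple normal crossing divisor, all
intersections of its components are connected, and some divisor
$A=-\sum m_iZ_i$ with $m_i>0$ is $f$-ample. Such resolutions exist by
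Hironaka's theorem. The dual complex $\Gamma$ has a vertex for each
surface $Z_i$, an edge for each double curve, and a triangle for each
triple point.

For a surface singularity, the link controls the resolution graph: the
number of independent cycles is at most the first Betti number of the
link. For a rational surface singularity the graph is a tree
(\cite{Artin}). Stepanov \cite{Stepanov} began to look for analogs in
higher dimensions. In dimension $3$ he proved that $H^2(\Gamma,\Q)=0$
for rational singularities, and that $\Gamma$ is contractible for
rational hypersurface singularities. Contractibility holds for all log
terminal singularities (\cite{dFKX}, see also \cite{Burke}). For
rational ones, $\Gamma$ is $\Q$-acyclic (\cite{ABW}) but need not be
contractible (\cite{Payne}). Kapovich and Koll\'ar \cite{KK} then
realized every finitely presented group as $\pi_1(M)$. Koll\'ar
\cite{KollarLinks,KollarSNC} realized every finite connected
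$2$-complex as $\Gamma$ up to homotopy, and every $\Q$-acyclic one by
a rational singularity.

These results went against the older view that links behave like
projective varieties. Koll\'ar \cite{KollarLinks} asks which spaces
are links and how much of this view survives. We show that one basic
feature of projective surfaces does survive. Surfaces of general type
with bounded $b_2$ have only finitely many fundamental groups, because
the Bogomolov--Miyaoka--Yau inequality bounds their volume. We prove a
similar statement for links.

Call a group \emph{rigid} if it is nontrivial, torsion-free and word
hyperbolic, and does not split over a trivial or infinite cyclic
subgroup. Our main result says that \emph{for every $b$ only finitely
many rigid groups are fundamental groups of links $M$ with
$b_2(M)\leq b$} (Theorem~\ref{T:links}). For example, infinitely many
integral homology $3$-spheres are hyperbolic. The fundamental group of
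each of them is that of a link, and also that of a homology
$5$-sphere. But only finitely many of them are groups of links which
are homology spheres (Corollary~\ref{C:spheres}).

Behind this result is an explicit restriction on $\Gamma$. After all
possible collapses, the $2$-dimensional part of $\Gamma$ consists of
surfaces glued along a graph. We show that in each connected component
of this part the graph has at most $3b_2(M)+3$ branch points, and we
bound the complexity of these points (Theorem~\ref{T:core}). This gives
short presentations for $\pi_1(\Gamma)$ when it has no cyclic
splittings (Theorem~\ref{T:presentation}). For an analytically
$\Q$-factorial rational singularity there are at most three branch
points in each component (Corollary~\ref{C:rational}). This can be
viewed as a threefold counterpart of Artin's tree.

We use the logarithmic Bogomolov--Miyaoka--Yau inequality
(\cite{Miyaoka}, \cite[Ch.~10]{Flips}, \cite{Langer}). The idea of
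playing it against a known Euler characteristic is familiar from the
study of log del Pezzo surfaces (\cite{KeelMcKernan}) and of
degenerations of surfaces (\cite{Ohno}). The difficulty here is that
$Z$ may have arbitrarily many components which contribute negatively to
the Euler characteristic. The new step is Lemma~\ref{L:main}, which
removes their contribution by using the negativity of $Z$. The method
is limited to dimension $3$, and we do not claim that the number of
branch points in Theorem~\ref{T:core} is optimal.

\section{Dual complexes}\label{S:complex}
From now on $f$ is a good resolution. For an edge $e=ij$ of $\Gamma$
put $C_e=Z_i\cap Z_j$. We call $e$ \emph{rational} or \emph{elliptic}
if $C_e$ is so. Let $E$ be the number of edges, and set
$$w_0=b_2(\Gamma),\qquad
w_1=\dim\coker\Bigl(\bigoplus_iH^1(Z_i,\Q)\to
\bigoplus_eH^1(C_e,\Q)\Bigr),$$
$$w_2=\sum_i\bigl(b_2(Z_i)-1\bigr)-E,\qquad N=3+3w_0+2w_1+w_2\,.$$
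To avoid confusion with $M$, we refer to the link of a vertex in a
$2$-complex as its \emph{local graph}.

\begin{definition}
The \emph{core} of $\Gamma$ is the largest union of triangles in which
every edge lies in at least two triangles. An edge of the core is
\emph{singular} if it lies in at least three of its triangles. A vertex
$v$ of the core is \emph{true} if it lies on at least three singular
edges. We write $\beta(v)$ for the first Betti number of the local
graph of $v$ in the core.
\end{definition}

If we collapse triangles through free edges for as long as possible,
the remaining triangles form the core. So $\Gamma$ is homotopy
equivalent to a wedge of circles and of the components of its core.

\begin{theorem}\label{T:core}
We have $N\leq 3b_2(M)+3$. Every connected component of the core of
$\Gamma$ has at most $N$ true vertices, and these vertices satisfy
$$\sum_v\bigl(\beta(v)-2\bigr)\leq 3N\,.$$
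\end{theorem}

We need some terminology. Let $D$ be a reduced simple normal crossing
divisor on a smooth projective surface $S$. The pair $(S,D)$ is
\emph{ruled} if there is a morphism from $S$ onto a curve whose general
fiber $F$ is $\PP^1$ and satisfies $D\cdot F\leq1$. A connected
component of $D$ is \emph{small} if it is a tree of rational curves
with negative definite intersection matrix. With $\chi$ denoting the
topological Euler characteristic, put
$$\eps(S,D)=\chi(S\setminus D)+\#\{\text{small components of }D\}\,.$$

Now we choose some vertices of $\Gamma$, one after another, and mark
some edges. At any moment, let $D_j$ be the sum of the unmarked double
curves on $Z_j$. Suppose that $(Z_j,D_j)$ is ruled for a vertex $j$ not
chosen before. Then we choose $j$, fix a fibration of $Z_j$ as above,
and mark the horizontal component of $D_j$ if there is one. This
component is a section. We stop when no such vertex is left. The chosen
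vertices are called \emph{ruled} and the others \emph{roots}.

In what follows $D_i$ refers to the final marking. For a root $i$ the
pair $(Z_i,D_i)$ is not ruled. We put $\eps_i=\eps(Z_i,D_i)$ and write
$D_i=T_i+\Delta_i$, where $T_i$ is the union of the small components.
Let $\Gamma_0\subset\Gamma$ consist of the roots, the edges $ij$ whose
curve lies in both $\Delta_i$ and $\Delta_j$, and the triangles bounded
by such edges.

\begin{proof}[Proof of Theorem~\ref{T:core}]
The first assertion follows from Lemma~\ref{L:negative}(b) below. By
Lemma~\ref{L:triangles}, a component of the core lies in a component
$B$ of $\Gamma_0$. We have $\sum_{i\in B}\eps_i\leq N$ by
Lemma~\ref{L:main}, and $\eps_i\geq0$ by Lemma~\ref{L:surface}(a).

Let $v$ be a true vertex. Its local graph has three vertices of valence
at least $3$. They cannot all be horizontal curves of a fibration with
$D_v\cdot F=2$, so $K_{Z_v}+D_v$ is big by Lemma~\ref{L:surface}(c).
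Parts (a) and (b) of that lemma give $\eps_v\geq1$ and
$\beta(v)-2\leq3\eps_v$. It remains to sum over $v$.
\end{proof}

For a set $\cE$ of edges, let $\nu_i(\cE)$ be the negative index of the
intersection matrix of those curves $C_e$, $e\in\cE$, which lie on
$Z_i$. Clearly $\nu_i(\cE)\leq b_2(Z_i)-1$.

\begin{lemma}\label{L:negative}
\textup{(a)} For every set $\cE$ of edges,
$|\cE|\leq\sum_i\nu_i(\cE)$.

\textup{(b)} We have $w_2\geq0$ and $w_0+w_1+w_2\leq b_2(M)$.
\end{lemma}
\begin{proof}
The self-intersection of $C_{ij}$ on $Z_i$ is $Z_j\cdot C_{ij}$. This
gives the triple point formula
$$m_j(C_{ij}^2)_{Z_i}+m_i(C_{ij}^2)_{Z_j}
=-A\cdot C_{ij}-\sum_{k:\ ijk\in\Gamma}m_k\,.$$
Attach real numbers $x_{ij}=-x_{ji}$ to the edges. Expanding the
squares and using this formula, we get
\begin{multline*}
\sum_i\frac1{m_i}\Bigl(\sum_jx_{ij}C_{ij}\Bigr)^2_{Z_i}\\
=-\sum_{ij}\frac{A\cdot C_{ij}}{m_im_j}\,x_{ij}^2
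-\sum_{ijk}\frac{(m_kx_{ij}+m_ix_{jk}+m_jx_{ki})^2}{m_im_jm_k}\,,
\end{multline*}
where the sums on the right run over edges and triangles. So this
quadratic form is negative definite. On $\mathbb{R}^{\cE}$ the $i$-th
term on the left is nonnegative on a subspace of codimension
$\nu_i(\cE)$. These subspaces must intersect in $0$, which proves (a).

Applying (a) to all edges gives $w_2\geq0$. The Mayer--Vietoris
spectral sequence of $Z$ degenerates at $E_2$ over $\Q$
(\cite{Deligne}), hence
$$b_2(Z)\geq w_0+w_1+\sum_ib_2(Z_i)-E\,.$$
Let $U$ be a regular neighborhood of $Z$ with boundary $M$. The kernel
of $H^2(U,\Q)\to H^2(M,\Q)$ is a quotient of
$H^2(U,M;\Q)\simeq H_4(Z,\Q)$. So $b_2(Z)-b_2(M)$ is at most the number
of vertices, and (b) follows.
\end{proof}

A curve of genus $g$ with $t$ marked points is \emph{hyperbolic} if
$2g-2+t>0$. We use the same word for a vertex of valence $t$ in a graph
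of curves. Part (a) of the next lemma is a known form of the
Bogomolov--Miyaoka--Yau inequality, and part (b) rests on the Noether
inequality of \cite{TZ}. We derive both in the form we need.

\begin{lemma}\label{L:surface}
Suppose that $(S,D)$ is not ruled.

\textup{(a)} We have $0\leq\vol(K_S+D)\leq3\eps(S,D)$.

\textup{(b)} If $K_S+D$ is big, then the dual graph of $D$ has first
Betti number at most $3\eps(S,D)+2$.

\textup{(c)} Let $H$ be a subgraph of the dual graph of $D$ in which
every rational curve has valence at least $2$. Suppose that $H$ has a
hyperbolic vertex and $K_S+D$ is not big. Then $S$ has a
$\PP^1$-fibration with $D\cdot F=2$ for which all hyperbolic vertices
of $H$ are horizontal.
\end{lemma}
\begin{proof}
Run the $(K_S+D)$-minimal model program (\cite{KM}), with final pair
$(S',D')$. All pairs that occur are dlt, so the surfaces have quotient
singularities and each contracted curve $C$ is $\PP^1$.

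(a) If $C$ is not in the boundary, it meets the boundary in at most one
point, by the connectedness theorem \cite[5.48]{KM}. Its contraction
then lowers the Euler characteristic of the complement by $1$ and does
not join two connected components of the boundary. If $C$ is in the
boundary, the complement changes only when $C$ is a whole connected
component, and then it gains a point. The corresponding component of
$D$ has been contracted to a rational singularity, so it is small.
Therefore $\chi(S'\setminus D')\leq\eps(S,D)$.

If $K_{S'}+D'$ is nef, the orbifold Bogomolov--Miyaoka--Yau inequality
(\cite[Ch.~10]{Flips}, \cite{Langer}) gives
$$\vol(K_S+D)=(K_{S'}+D')^2\leq3\chi_{\mathrm{orb}}(S'\setminus D')
\leq3\chi(S'\setminus D')\,.$$
Otherwise the volume is $0$. Since $(S,D)$ is not ruled, $S'$ then has
Picard number $1$ and $-(K_{S'}+D')$ is ample. By adjunction each
component of $D'$ is $\PP^1$ and meets the others in at most one point.
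Any two components meet, so there are at most two of them, and
$\chi(D')\leq3=\chi(S')$.

(b) Put $p=h^0(K_S+D)$. The first Betti number of the graph is the
dimension of the weight $4$ part of $H^2(S\setminus D)$, so it is at
most $p$ (\cite{Deligne}). By (a) it suffices to prove
$\vol(K_S+D)>p-3$, and we may assume $p\geq2$.

Let $P$ be the positive part of $K_S+D$ and $L$ the moving part of
$|K_S+D|$. Then $P^2\geq P\cdot L\geq L^2$. If $|L|$ maps $S$ onto a
surface, then $L^2\geq p-2$. Otherwise $L\equiv aF$, where $F$ is an
irreducible moving curve and $a\geq p-1$. If $F^2>0$ we are done.

So let $F$ be a fiber of a morphism onto a curve, and let $(S'',D'')$
be the minimal model over this curve. A curve $C\subset S''$ with
$C^2<0$ satisfies
$(K_{S''}+D'')\cdot C\geq(K_{S''}+C)\cdot C\geq-2$. Hence the big
divisor $K_{S''}+D''+2F$ is nef. Its pull-back $Q$ to $S$ has
$Q\cdot F=(K_S+D)\cdot F\geq1$, and $(1+\frac2a)(K_S+D)-Q$ is
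numerically equivalent to an effective divisor. As $Q$ is nef, the same
holds for $(1+\frac2a)P-Q$. Thus
$$P^2\geq aP\cdot F\geq\frac{a^2}{a+2}>a-2\geq p-3\,.$$

(c) As long as no curve of $H$ has been contracted, adjunction shows
that the log canonical divisor has degree at least $2g-2+t\geq0$ on
each of them. So none of them is ever contracted, and $K_{S'}+D'$ has
positive degree on the hyperbolic ones. It is therefore nef, and it is
semiample by log abundance (\cite[Ch.~11]{Flips}). It defines a
fibration over a curve with $(K_S+D)\cdot F=0$, for which the
hyperbolic curves are horizontal. Since $D\cdot F>0$, we get
$F\simeq\PP^1$ and $D\cdot F=2$.
\end{proof}

\begin{lemma}\label{L:triangles}
Let $\Gamma'\subset\Gamma$ be a subcomplex in which no rational edge
lies in exactly one triangle. Then all triangles of $\Gamma'$ belong to
$\Gamma_0$.
\end{lemma}
\begin{proof}
Suppose that $j$ is the first ruled vertex lying in a triangle of
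$\Gamma'$. The edges marked before $j$ was chosen contain earlier ruled
vertices, so they lie in no triangle of $\Gamma'$. The other double
curves on $Z_j$ are components of fibers and at most one section. They
form a forest with at most one irrational curve. A subgraph of this
forest which has an edge has at least two leaves, hence a rational
leaf. This contradicts the hypothesis.

So the triangles of $\Gamma'$ contain only roots and unmarked edges. If
one of their edges gave a curve in some $T_i$, then the local graph of
$i$ in $\Gamma'$ would contain a nontrivial subtree of $T_i$ as a
component. It would again have a rational leaf.
\end{proof}

\begin{lemma}\label{L:main}
For every connected component $B$ of $\Gamma_0$ we have
$$\sum_{i\in B}\eps_i\leq N,\qquad\text{and hence}\qquad
\sum_{i\in B}\vol(K_{Z_i}+D_i)\leq3N\,.$$
\end{lemma}
Both inequalities are equalities for a cone over a fake projective
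plane.
\begin{proof}
By a \emph{cluster} we mean either the set of unmarked double curves in
one fiber of $Z_j$, where $j$ is ruled, or the set of curves in one
small component of $D_i$, where $i$ is a root. A cluster is a forest of
rational curves. On a given surface, an unmarked double curve which
meets a curve of a cluster belongs to that cluster.

An unmarked edge $ij$ has two \emph{sides}: its curve considered on
$Z_i$ and on $Z_j$. Each side lies either in a cluster or in the
divisor $\Delta$ of a root. For $i\in B$ write $\Delta_i=D_i^B+R_i$,
where $D_i^B$ is formed by the edges of $B$. Introduce three sets:
\begin{itemize}
\item $\cR$, the edges with a side in some $R_i$, $i\in B$ (the other
side then lies in a cluster, and we call it \emph{red});
\item $\cC$, the clusters which contain a red curve;
\item $\cS$, the edges with both sides in clusters from $\cC$.
\end{itemize}
Let $E_B$ be the number of edges of $B$ and $t_i$ the number of curves
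in $T_i$. Put
$$x=\sum_{i\in B}\bigl(b_2(Z_i)-1-t_i\bigr)-E_B,\qquad
y=\sum_{i\in B}\chi(R_i\setminus D_i^B)\,.$$

\emph{Step 1. The Euler characteristic.} Suppose that two edges $ij$,
$ik$ of $B$ lie in a triangle of $\Gamma$. Then $jk$ joins two roots,
so it is unmarked, and its curve meets $\Delta_j$ and $\Delta_k$. Hence
the triangle is in $B$. It follows that the nodes of the divisors
$D_i^B$ are exactly the corners of the triangles of $B$.

Let $g$ be the sum of the genera of the curves $C_e$, $e\in B$, and let
$q$ be the sum of the irregularities of the surfaces $Z_i$, $i\in B$.
Summing the equalities $\eps_i=\chi(Z_i)-t_i-\chi(\Delta_i)$, we obtain
$$\sum_{i\in B}\eps_i=3\chi(B)+4(g-q)+x-y\,.$$
Here $\chi(B)\leq1+w_0$, since $\Gamma$ has dimension at most $2$. Also
$2(g-q)\leq w_1$, since the cokernel defining $w_1$ maps onto the
analogous cokernel for $B$. So it remains to prove $x-y\leq w_2$. This
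is the sum of the next two steps.

\emph{Step 2. $x+|\cS|-|\cC|\leq w_2$.} Let $\cE$ be the set of
unmarked edges outside $B$, $\cR$ and $\cS$. Let $s_i$ be the number of
sides of edges from $\cR\cup\cS$ which lie in clusters on $Z_i$, and
let $c_i$ be the number of clusters from $\cC$ on $Z_i$. Thus
$\sum s_i=|\cR|+2|\cS|$. We claim that
\begin{align*}
b_2(Z_i)-2&\geq\nu_i(\cE)+s_i-c_i&&\text{if $i$ is ruled,}\\
t_i&\geq\nu_i(\cE)+s_i&&\text{if $i\in B$,}\\
b_2(Z_i)-1&\geq\nu_i(\cE)+s_i&&\text{if $i$ is a root outside $B$.}
\end{align*}
In the first case, $b_2(Z_i)-2$ is the sum of $n-1$ over all fibers,
where $n$ is the number of components of the fiber. A fiber without a
cluster from $\cC$ contributes at most $n-1$ to $\nu_i(\cE)$ and
nothing to $s_i$. A fiber with such a cluster contributes at most $n$
to $\nu_i(\cE)+s_i$. In the second case all curves concerned lie in
$T_i$. In the third case $T_i$ is negative definite and disjoint from
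$\Delta_i$, so $\nu_i(\cE)+s_i$ is at most the negative index of $D_i$.

Now add these inequalities and apply Lemma~\ref{L:negative}(a). If $r$
is the number of ruled vertices, we get
$$\sum_i\bigl(b_2(Z_i)-1\bigr)\geq
x+E_B+r+|\cE|+|\cR|+2|\cS|-|\cC|\,.$$
There are at most $r$ marked edges, so
$E\leq E_B+r+|\cE|+|\cR|+|\cS|$. This proves the assertion.

\emph{Step 3. $y\geq|\cC|-|\cS|$.} For $\Phi\in\cC$, let $a_\Phi$ be
the number of points where two red curves of $\Phi$ meet. Let
$k_\Phi\geq1$ be the number of connected components of the red part of
$\Phi$. Since $\Phi$ is a forest, $|\cR|=\sum(a_\Phi+k_\Phi)$.

All curves of $R_i$ are rational. So $y$ equals $2|\cR|$ minus the
number of nodes of the divisors $\Delta_i$, $i\in B$, which lie on
$R_i$. Such a node is the corner at $i$ of a triangle $ijk$ with
$C_{ij}\subset R_i$ and $C_{ik}\subset\Delta_i$. These corners are of
three kinds.

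(i) The edge $jk$ is marked. If it was marked by $k$, then $k$ is ruled
and $C_{ik}\subset R_i$, so we may assume that it was marked by $j$.
The triple point is then the point where the section of $Z_j$ meets a
cluster from $\cC$. A section meets each fiber once, so there are at
most $|\cC|$ such corners.

(ii) The edge $jk$ is unmarked and $ik\in B$. Then $C_{jk}$ lies in
$\Delta_k$, and on $Z_j$ it lies in the cluster of $C_{ij}$. So the
triple point is a common point of two red curves. Each such point
accounts for at most two corners, which gives at most $2\sum a_\Phi$
corners in total.

(iii) The edge $jk$ is unmarked and $C_{ik}\subset R_i$. Then
$jk\in\cS$. Assign each $e\in\cS$ to the cluster $\Phi$ of one of its
sides, and let $\mu_e$ be the number of red curves of $\Phi$ which meet
$C_e$. At most $\mu_e$ corners of this kind are opposite to $e$.
Contracting the red components of $\Phi$ to points leaves a forest, so
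the edges assigned to $\Phi$ satisfy $\sum(\mu_e-1)\leq k_\Phi-1$.
Hence there are at most $|\cS|+\sum(k_\Phi-1)$ such corners.

Altogether,
\begin{align*}
y&\geq2\sum(a_\Phi+k_\Phi)-|\cC|-2\sum a_\Phi-|\cS|-\sum(k_\Phi-1)\\
&=\sum k_\Phi-|\cS|\ \geq\ |\cC|-|\cS|\,.
\end{align*}
This proves the first inequality of the lemma. The second follows from
Lemma~\ref{L:surface}(a).
\end{proof}

\section{Presentations and rational singularities}
A group \emph{splits} over a subgroup if it is an HNN extension or a
nontrivial amalgamated product over it. Among cyclic groups we include
the finite and the trivial ones.

\begin{theorem}\label{T:presentation}
If $G=\pi_1(\Gamma)$ does not split over a cyclic subgroup, then
$$G\simeq\langle x_1,\dots,x_r\mid u_1^{n_1},\dots,u_l^{n_l}\rangle,$$
where $r\leq3N+1$ and the words $u_s$ have total length at most $12N$.
If $G$ is also torsion-free, all $n_s$ can be taken equal to $1$. In
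particular, only finitely many such torsion-free groups occur for a
given $b_2(M)$.
\end{theorem}
\begin{proof}
We may assume that $G$ is not cyclic. Since $G$ is freely
indecomposable, it is the fundamental group of one component of the
core. Let $\Sigma$ be the graph formed by all vertices and all singular
edges of this component. The complement of a regular neighborhood of
$\Sigma$ is a surface. Cut the component along the boundary circles of
this surface, and cut the surface further into discs, annuli, M\"obius
bands and pairs of pants.

Let $\cP$ be the piece given by Lemma~\ref{L:piece} below. Let $u_s$ be
the classes of its walls and $n_s$ their orders in $G$, with $n_s=0$
for infinite order. The group of the part beyond the $s$-th wall maps
onto $\langle u_s\rangle\simeq\ZZ/n_s$. By van Kampen's theorem these
maps define an inverse to the natural homomorphism
$\pi_1(\cP)/\langle\!\langle u_s^{n_s}\rangle\!\rangle\to G$. If $G$ is
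torsion-free, each $n_s$ is $0$ or $1$.

If $\cP$ is a pair of pants, we are done. Otherwise, as $G$ is not
cyclic, $\cP$ retracts onto a component $\Sigma_0$ of $\Sigma$ which
contains a true vertex. For a true vertex $v$, let $d_v$ be its valence
in $\Sigma_0$. Let $t_e$ be the number of triangles of the core on an
edge $e$. Counting in the local graph, we get
$$d_v\leq\sum_{e\ni v}(t_e-2)\leq2\beta(v)-2,\qquad
\sum_{e\ni v}t_e\leq6\beta(v)-6\,,$$
where the sums run over singular edges. By Theorem~\ref{T:core},
$\pi_1(\cP)$ is free of rank at most
$1+\frac12\sum_v(d_v-2)\leq1+3N$.

Choose generators dual to a set of arcs of $\Sigma_0$ between true
vertices. The number of occurrences of a generator in the cyclically
reduced words $u_s$ is at most $t_e$ for either end edge $e$ of its
arc. So the total length is at most $3\sum_v(\beta(v)-1)\leq12N$.
\end{proof}

The following is a standard argument of Bass--Serre theory.

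\begin{lemma}\label{L:piece}
Let a finite connected complex with fundamental group $G$ be cut into
pieces along disjoint connected bicollared subcomplexes, called walls.
Suppose that $G$ does not split over the image of the group of any
wall. Then every wall separates, and there is a piece $\cP$ such that
the part beyond each wall of $\cP$ has the same image in $G$ as the
wall. In particular, $\pi_1(\cP)\to G$ is onto.
\end{lemma}
\begin{proof}
Apply van Kampen's theorem to one wall and replace all groups by their
images in $G$. This presents $G$ as an HNN extension or an amalgamated
product over the image of the wall. So the wall separates, and one of
its sides has the same image as the wall. Direct the wall away from
that side. The pieces and walls form a finite directed tree, and we
take a sink of this tree for $\cP$.
\end{proof}

\begin{corollary}\label{C:rational}
Let $o\in X$ be a rational singularity whose analytic local class group
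has rank $\rho$. Then Theorems~\ref{T:core} and \ref{T:presentation}
hold with $N\leq\rho+3$. In particular, if $X$ is analytically
$\Q$-factorial, then each component of the core has at most $3$ true
vertices. If moreover $\pi_1(\Gamma)$ is torsion-free and has no cyclic
splitting, it has a presentation with at most $10$ generators and with
relators of total length at most $36$.
\end{corollary}
\begin{proof}
It is shown in \cite[\S2]{Stepanov} that $H^2(Z,\mathcal{O}_Z)=0$ and
that the Mayer--Vietoris spectral sequence for $\mathcal{O}_Z$
degenerates at $E_2$ (see also \cite{ABW}). Its terms $E_2^{2,0}$ and
$E_2^{1,1}$ have dimensions $w_0$ and $w_1/2$. So $w_0=w_1=0$, and
$N\leq b_2(M)+3$ by Lemma~\ref{L:negative}(b). The class group of a
rational singularity is $H^2(M,\ZZ)$ (\cite{Flenner}), hence
$b_2(M)=\rho$.
\end{proof}

\section{Links}
\begin{theorem}\label{T:links}
For every $b$ there are, up to isomorphism, only finitely many rigid
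groups which are fundamental groups of links $M$ of normal isolated
threefold singularities with $b_2(M)\leq b$.
\end{theorem}

We use the following standard properties of a torsion-free hyperbolic
group. The centralizer of a nontrivial element is a maximal cyclic
subgroup and is its own normalizer. If the group is not cyclic, it has
no nontrivial normal abelian subgroup, and its subgroups of finite
index have trivial center. Note also that the fundamental group of a
compact real surface is never rigid.

\begin{proof}
Let $G=\pi_1(M)$ be rigid. By Lemma~\ref{L:meridians} below,
$G\simeq\pi_1(Z)$. Recall that $N\leq3b+3$.

For a subcomplex $\Gamma'\subset\Gamma$, let $\cZ(\Gamma')$ be the
space glued from the products $Z_\sigma\times\sigma$, where $\sigma$
runs over the simplices of $\Gamma'$ and $Z_\sigma$ is the
corresponding stratum. It projects onto $\Gamma'$, and $\cZ(\Gamma)$ is
homotopy equivalent to $Z$.

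\emph{Step 1. Reduction to $\Gamma_0$.} Deleting a rational edge which
lies in exactly one triangle, together with this triangle, does not
change the fundamental group of $\cZ$. A rational edge which lies in no
triangle gives a free splitting, necessarily trivial. So after deleting
it one of the components still has group $G$. We arrive at a connected
subcomplex $\Gamma'$ with $\pi_1(\cZ(\Gamma'))\simeq G$ in which every
rational edge lies in at least two triangles.

By Lemma~\ref{L:triangles}, all triangles and all rational edges of
$\Gamma'$ are in $\Gamma_0$. Unmarked edges outside $\Gamma_0$ are
rational, so the edges of $\Gamma'$ outside $\Gamma_0$ are marked. Let
$j$ be the first ruled vertex of $\Gamma'$. An edge at $j$ marked by a
later vertex lies in a fiber of $Z_j$ and is rational. So the only
possible edge of $\Gamma'$ at $j$ is the section marked by $j$. This
edge is present, since otherwise $G=\pi_1(Z_j)$ would be a surface
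group. The section has the same fundamental group as $Z_j$, so we may
delete it together with $j$.

Repeating this, we may assume $\Gamma'\subset\Gamma_0$. Call a vertex
$i$ of $\Gamma'$ \emph{big} if $K_{Z_i}+D_i$ is big. By
Lemmas~\ref{L:surface}(a) and \ref{L:main}, there are at most $N$ big
vertices, and each has $\vol(K_{Z_i}+D_i)\leq3N$.

\emph{Step 2. Reduction to one piece.} On each curve $C_e$,
$e\in\Gamma'$, take as marked points those given by the triangles of
$\Gamma'$. Let $\Sigma$ be the graph formed by all vertices and all
hyperbolic edges of $\Gamma'$. Any other edge is either rational and
lies in two triangles, or elliptic and lies in none. Cut $\Gamma'$ at
the midpoints of these elliptic edges and along the circles which bound
a regular neighborhood of $\Sigma$. This cuts $\cZ(\Gamma')$ along
walls with fundamental groups $\ZZ^2$ or $\ZZ$. Their images in $G$ are
cyclic, so Lemma~\ref{L:piece} gives a piece $\cP$.

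Let $A_s$ be the groups of the walls of $\cP$ and $W_s$ the parts
beyond them. Let $G'$ be the quotient of $\pi_1(\cP)$ by the normal
closure of those $A_s$ which have trivial image in $G$. We claim that
the surjection $G'\to G$ is an isomorphism.

Suppose that $A_s$ has nontrivial image. This image is $\ZZ$ and is
also the image of $\pi_1(W_s)$, so the map
$A_s\to L_s=H_1(W_s,\Q)$ is nonzero. It is then injective. This is
clear if $A_s=\ZZ$. If the wall is an elliptic curve $C$, then $W_s$
retracts onto $\cZ(\Gamma'')$ for a subcomplex $\Gamma''$. So
$H_1(C,\Q)\to L_s$ is a morphism of mixed Hodge structures
(\cite{Deligne}), and its source is irreducible.

For each such $s$ let $K_s$ be the kernel of $A_s\to G'$, and
amalgamate $G'$ with $L_s/K_s$ over $A_s/K_s$. We get a group
$\widetilde G$ which contains $G'$. Map $\pi_1(W_s)$ to $L_s/K_s$ for
these $s$, and trivially for the others. By van Kampen's theorem the
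inclusion $G'\subset\widetilde G$ factors through $G$, which proves the
claim.

It is thus enough to show that $\pi_1(\cP)$, together with the
conjugacy classes of the images of its walls, belongs to a finite list
depending only on $b$.

\emph{Step 3. The piece contains a big vertex.} If $\cP$ lies over a
component of the complement of the neighborhood of $\Sigma$, then $G'$
is the group of a compact surface, which is impossible. So $\cP$
retracts onto $\cZ(\Sigma_0)$ for a component $\Sigma_0$ of $\Sigma$.

Suppose that $\Sigma_0$ is a single vertex $i$ which is not big. Then
$Z_i$ is not of general type and its group is not virtually abelian. By
the classification of surfaces, $Z_i$ is fibered over a curve with
rational or elliptic general fiber. The group of the fiber has normal
abelian, hence trivial, image in $G$. Loops around multiple fibers then
have finite order and die too. So $G$ is a quotient of the group of the
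base, which must have genus at least $2$. The walls of $\cP$ are
carried by cycles of rational curves and by elliptic curves, and these
lie in fibers. Hence $G'$ is the group of the base, a contradiction.

Next consider a vertex $i$ which is not big and lies on a hyperbolic
edge. Apply Lemma~\ref{L:surface}(c) to its local graph $H$ in
$\Gamma'$. A fiber is a tree of rational curves and meets the
horizontal part of $D_i$ with total multiplicity $2$. Since $H$ has no
rational leaves, its part in a fiber is a chain joining two horizontal
branches. We regard a node between two sections as a chain of length
zero. There are three possibilities:
\begin{itemize}
\item $H$ contains two sections, and the fibration identifies them as
pointed curves;
\item $H$ contains a double section, and its involution preserves the
marked points;
\item $H$ is a single section without marked points.
\end{itemize}
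Replacing $Z_i$ by the base of the fibration does not change
fundamental groups, and contracts the chains. So in the first case
$\Sigma_0$ passes through $i$ and carries a pointed curve along
isomorphically. In the other cases $\Sigma_0$ ends at $i$, and the
curve is divided there by an involution, possibly the identity.

Suppose now that $\Sigma_0$ has an edge but no big vertex. Then it is a
cycle or a path, and it carries a single hyperbolic pointed curve $C$.
The automorphism group of this pointed curve is finite. So $\cP$ has
the fundamental group of $(C\times S^1)/\Lambda$, where $\Lambda$ is a
finite cyclic or dihedral group acting on both factors. The walls lie
in fibers of the projection to $C/\Lambda$. These fibers are circles or
segments, and their loops normally generate the kernel of
$\pi_1(\cP)\to\pi_1(C/\Lambda)$. The class of $S^1$ centralizes the
image of $\pi_1(C\times S^1)$, which has finite index, so it dies in
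$G$. Every loop in a fiber then has finite order in $G$ and dies as
well. Hence $G'\simeq\pi_1(C/\Lambda)$, again a contradiction.

\emph{Step 4. Finiteness.} Pairs $(S,D)$ with $0<\vol(K_S+D)\leq3N$ are
log birationally bounded (\cite[Theorem~3.1]{HMX1},
\cite[Theorem~1.3]{HMX2}). That is, there is a family of simple normal
crossing pairs $(S_t,D_t)$ over a base of finite type with the
following property. For each such $(S,D)$ there is a birational map
$S_t\dashrightarrow S$ for some $t$, such that $D_t$ contains the
strict transform of $D$ and all curves contracted by this map.

Let $i$ be a big vertex with local graph $H$, and let $\widetilde S$ be
a common resolution of $Z_i$ and the corresponding $S_t$. The three
surfaces have the same fundamental group. Lift the curves of $H$ to
$\widetilde S$. For each edge of $H$ whose node has been blown up,
insert the chain of exceptional curves joining the two branches. This
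subdivides $H$, and each curve of the new graph maps either to a point
of $S_t$ or isomorphically onto a component of $D_t$.

The curves mapped to a given point form a forest of rational curves,
each of valence at least $2$. At most two edges lead out of this
forest, because $D_t$ has at most two branches at the point. So the
forest is a chain of curves of valence $2$. We may therefore replace
$(Z_i,H)$ by $S_t$ and a subgraph of the dual graph of $D_t$. This
changes neither the hyperbolic pointed curves nor $\pi_1(\cP)$ with its
wall subgroups.

By Step 3, these groups are now determined by the following data: at
most $N$ pairs $(S_t,D_t)$, a subgraph of the dual graph of each $D_t$,
and, for each hyperbolic pointed curve in these subgraphs, either an
isomorphism with another such curve or an involution. Isomorphisms of
hyperbolic pointed curves in a family are parametrized by a scheme of
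finite type. So all these data vary in one family of finite type. By
semialgebraic triviality (\cite{Hardt}) they have only finitely many
topological types.
\end{proof}

\begin{lemma}\label{L:meridians}
If $G=\pi_1(M)$ is torsion-free and hyperbolic, then
$G\simeq\pi_1(Z)$.
\end{lemma}
\begin{proof}
The group $\pi_1(Z)$ is the quotient of $G$ by the normal closure of
the meridians of the surfaces $Z_i$. Suppose that some meridians are
nontrivial. Let $Z_I=\bigcup_{i\in I}Z_i$ be a connected component of
the union of the corresponding surfaces, and let $U_I$ be the union of
their tubular neighborhoods $U_i$.

The meridian of $Z_i$ is central in $\pi_1(U_i\setminus Z)$. In
particular, the meridians of two adjacent surfaces from $Z_I$ commute,
so they lie in the same maximal cyclic subgroup of $G$. Carrying this
subgroup along a loop in $U_I\setminus Z$, we see that the loop
normalizes it, and hence belongs to it. The surfaces which meet $Z_I$
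without lying in it have trivial meridians. We thus obtain a
homomorphism $\pi_1(U_I\setminus Z_I)\to\ZZ$ with nonzero values $a_i$
on the meridians, $i\in I$.

By the Gysin sequence, the divisor $L=\sum a_iZ_i$ has zero class in
$H^2(U_I,\ZZ)$, so $L^2\cdot A=0$. But on a general surface in $|kA|$,
$k\gg0$, the divisor $L$ cuts out a nonzero exceptional cycle. Such a
cycle has negative self-intersection (\cite{Mumford}), a contradiction.
\end{proof}

The fundamental group of a closed negatively curved manifold of
dimension at least $3$ is rigid, so Theorem~\ref{T:links} applies to
all such groups. It also yields obstructions for $5$-manifolds with
trivial homology.

\begin{corollary}\label{C:spheres}
Only finitely many closed hyperbolic $3$-manifolds have the fundamental
group of a link $M$ which is a rational homology sphere. There are
smooth integral homology $5$-spheres $M_k$ such that, for every $b$ and
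all $k\geq k(b)$, the manifold $M_k\,\#\,b(S^2\times S^3)$ is not
homotopy equivalent to the link of a normal isolated threefold
singularity.
\end{corollary}
\begin{proof}
The first assertion follows from Theorem~\ref{T:links} and Mostow
rigidity. For the second, let $V_k$ be the result of $1/k$ surgery on
the figure-eight knot. For large $k$ these are hyperbolic homology
spheres with pairwise nonisomorphic groups, by Thurston's Dehn filling
theorem. Let $M_k$ be the boundary of
$(V_k\setminus\text{ball})\times D^3$. It is a homology $5$-sphere with
the same fundamental group as $V_k$, and Theorem~\ref{T:links} applies.
\end{proof}

\end{document}
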